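\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\av}[1]{[\![#1]\!]}
\begin{document}
\title{Non-uniqueness in law for a surface growth PDE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the martingale problem for the one-dimensional surface growth equation with space-time white noise is ill posed, even among solutions that satisfy the energy inequality. For every $s<\frac12$ there is a dense set of initial conditions in $H^s$ that admit two energy martingale solutions whose laws separate immediately. No force is added to the equation. As a consequence, Markov selections are not unique. Immediate separation is impossible in $H^{1/2}$.
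\end{abstract}

\section{Introduction}
We study the equation
\begin{equation}\label{e:main}
\partial_th=-h_{xxxx}-\beta h_{xx}-(h_x^2)_{xx}+\eta
\end{equation}
on a circle of length $L$, where $\beta\in\R$ and $\eta$ is space-time white noise. It models the height of a growing amorphous film, see Raible, Linz \& H\"anggi \cite{RLH}. For $\beta=1$, and with $-h$ in place of $h$, it is the equation of Bl\"omker, Flandoli \& Romito \cite{BFR}.

The non-linearity does not change the $L^2$ norm, and this gives global weak solutions. The critical Sobolev space for the scaling is $H^{1/2}$, however. In this respect \eqref{e:main} is a scalar analogue of the three-dimensional Navier--Stokes equations, and the uniqueness of its weak solutions is the main problem left open in \cite{BFR}.

\subsubsection*{Known results on the model}
We refer to Bl\"omker \& Romito \cite{BR15} for a survey.
\begin{itemize}
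\item[$\triangleright$] Weak martingale solutions exist (Bl\"omker, Gugg \& Raible \cite{BGR}).
\item[$\triangleright$] From every initial condition in $L^2$ there is a solution satisfying an energy inequality, and one can select a Markov family of such solutions. Every selection is strong Feller on $H^1$ and, for $\beta=0$, has a unique invariant measure \cite{BFR}.
\item[$\triangleright$] Without noise there is a local theory in critical spaces (Bl\"omker \& Romito \cite{BR09,BR12}) and a partial regularity theory (O\.za\'nski \& Robinson \cite{OR}, and Cheng, Li \& Wei \cite{CLW} with a force). It is not known whether smooth solutions can blow up, see Lee \cite{Lee}.
\end{itemize}
We know of no earlier non-uniqueness result for the model.

\subsubsection*{Main results}
We answer the uniqueness question of \cite{BFR} in the negative. Energy martingale solutions are not unique in law for a dense set of data in $H^s$, for each $s<\frac12$ (Theorem \ref{t:main}), and there is more than one Markov selection (Corollary \ref{c:markov}). The two laws are almost singular at arbitrarily small times, which cannot happen for data in $H^{1/2}$ (Proposition \ref{p:half}). These results concern rough data. They do not decide whether smooth solutions blow up, or whether the invariant measure depends on the selection. The proof uses the noise, so it does not cover the deterministic equation.

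Here is the idea. A localised bump $h_0=m''$ of large amplitude dissipates in a way that we are unable to describe. Seen from far away, it leaves behind a multiple $Q\delta''$ of the second derivative of a Dirac mass, where $Q=\int m-\iint h_x^2$.

We first show that for some bumps the mean of $Q$ responds strongly to perturbations as small as the noise. The argument is indirect. By means of a modulational instability of short waves on steep slopes, we join two bumps with different mean values of $Q$ by a chain of very accurate approximate solutions, run forward or backward in time. Some link of this chain must be sensitive. Then we show that many small copies of a sensitive bump evolve almost independently. By the law of large numbers, their remnants reliably produce the perturbation to which a larger bump is sensitive. Iterating, we obtain a cascade that carries one bit of information from infinitely small scales to a fixed scale.

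\subsubsection*{A comparison with previous results on non-uniqueness}
For the Navier--Stokes equations, Jia \& \v Sver\'ak \cite{JS} reduced the non-uniqueness of Leray--Hopf solutions to the instability of a self-similar solution. Non-uniqueness was proved with a force by Albritton, Bru\'e \& Colombo \cite{ABC}, and without a force, with computer assistance, by Hou, Wang \& Yang \cite{HWY}. Two later constructions, one of them by a viscous cascade, are reported in \cite{GYSHA}. With noise, non-uniqueness in law was obtained outside the Leray--Hopf class in \cite{HZZ1}, and inside it, with a specially chosen force, in \cite{BJLZ,HZZ2}. Our proof does not use an unstable self-similar solution, and it never identifies the sensitive state.

We borrow several ideas. Coiculescu \& Palasek \cite{CP} obtained non-uniqueness from an inverse cascade in which dissipating small scales generate larger ones through the quadratic term. The picture of a cascade of errors goes back to Lorenz \cite{Lor}, and the use of many unreliable components to transmit a signal to von Neumann \cite{vN}. The instability is that of Benjamin \& Feir \cite{BF}. Lemma \ref{l:critical} uses the algebraic solvability of underdetermined equations, as in Gromov \cite{Gro}. Lemma \ref{l:apriori} contains a version of the $\varepsilon$-regularity theorem of \cite{OR}. Section \ref{s:tools} uses coupling by change of measure, as in \cite{ATW}.

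\subsubsection*{Layout of the paper}
Section \ref{s:mp} contains the definitions. In Section \ref{s:main} we derive the main results from two propositions, which are proved in Sections \ref{s:transfer} and \ref{s:sens}. The chain is constructed in Section \ref{s:chain}. Sections \ref{s:apriori} and \ref{s:tools} collect a priori estimates and coupling lemmas, and depend only on Section \ref{s:mp}.

\section{The martingale problem}\label{s:mp}
\subsection{Solutions to the martingale problem}
The spatial mean of $h$ does not enter the non-linearity. As in \cite{BFR}, we remove it in the definition of solution, and write $H^s_{per}$, $L^2_{per}$ for spaces of periodic functions with zero mean. Let $\xi$ be the canonical process on $C([0,\infty);H^{-4}_{per})$ and $(\mathcal B_t)$ its filtration. The following is the notion introduced in \cite[Section 2]{BFR}.

\begin{definition}\label{d:energy}
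A probability measure $P$ is an \emph{energy martingale solution} starting at $h_0\in L^2_{per}$ if the following hold.
\begin{itemize}
\item[\textsf{[E1]}] Almost surely $\xi(0)=h_0$ and $\xi\in L^2_{loc}H^1$, and
$$W(t)=\xi(t)-h_0+\int_0^t\bigl(\xi_{xxxx}+\beta\xi_{xx}+(\xi_x^2)_{xx}\bigr)$$
is a cylindrical $(\mathcal B_t)$-Wiener process on $L^2_{per}$.
\item[\textsf{[E2]}] With $Z(t)=\int_0^te^{-(t-r)\partial_x^4}dW(r)$ and $V=\xi-Z$, almost surely $V\in L^\infty_{loc}L^2\cap L^2_{loc}H^2$.
\item[\textsf{[E3]}] For $r=0$ and almost every $r>0$, and for all $t\ge r$, almost surely $\mathcal E_t\le\mathcal E_r$, where
$$\mathcal E_t=\tfrac12\|V(t)\|_2^2+\int_0^t\bigl(\|V_{xx}\|_2^2-\beta\langle V_x,V_x+Z_x\rangle+\langle2V_xZ_x+Z_x^2,V_{xx}\rangle\bigr).$$
\end{itemize}
\end{definition}

We write $d_{TV}(\mu,\mu')=\sup_E|\mu(E)-\mu'(E)|$.

\subsection{The truncated equation}\label{ss:trunc}
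Let $F(u)=u^2$ for $|u|\le N$ and $F(u)=2N|u|-N^2$ otherwise. Then $0\le F(u)\le u^2$ and $|F(u)-F(u')|\le|u^2-u'^2|$. Most of the paper deals with
\begin{equation}\label{e:trunc}
\partial_th+h_{xxxx}+\beta h_{xx}+F(h_x)_{xx}=\nu\eta
\end{equation}
on a circle of length $\Lambda$, with the spatial mean retained. Since $F$ is Lipschitz, this equation is globally well posed in $C^1$. The map $h\mapsto h(\ell x,\ell^4t)$ changes the parameters by
\begin{equation}\label{e:scaling}
(\nu,\beta,N,\Lambda)\mapsto(\ell^{3/2}\nu,\ \ell^2\beta,\ \ell N,\ \Lambda/\ell).
\end{equation}
We may therefore work under the standing assumptions that $\nu$ is small, $|\beta|\le\nu$ and $4\le\Lambda\le1/\nu$. \emph{All estimates are uniform in $N$, $\beta$ and $\Lambda$.} An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\nu^\infty)$, that is, $O(\nu^k)$ for every $k$.

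We regard functions on the circle as periodic functions on $\R$. The kernel $G_t$ of $\exp(-t(\partial_x^4+\beta\partial_x^2))$ satisfies
\begin{equation}\label{e:kernel}
|\partial_x^kG_t(x)|\le C_kt^{-(k+1)/4}\exp(-|x|t^{-1/4}),\qquad\beta^2t\le1 .
\end{equation}
Let $Z^\nu=\nu G*\eta$. Fix $c>0$ and let $\nu\le T\le\min(\Lambda^4,1/\nu)$. Scaling and the usual Gaussian bound for suprema give, w.o.p.,
\begin{equation}\label{e:noise}
|Z^\nu|+T^{1/4}|Z^\nu_x|\le\nu^{1-c}T^{3/8}\qquad\text{for }t\le T.
\end{equation}

We shall refer to the following consequences as the \emph{short time estimates}. If $\|h_x(0)\|_\infty\le K$, with $K\ge1$, then w.o.p.\ $|h_x|\le CK$ for $t\le cK^{-4}$. The difference $d$ of two solutions with slopes $O(K)$ solves a linear equation containing a term $(bd_x)_{xx}$, with $|b|\le CK$. In Duhamel's formula this term contributes at most $CKt^{1/2}\sup|d_x|$ to $d$, and at most $CKt^{1/4}\sup|d_x|$ to $d_x$. If the two solutions have the same noise, $\|d\|_2$ grows at most like $\exp(CK^4t)$.

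\subsection{Seeds}
Let $\varepsilon_0\le1/10$ be the absolute constant fixed in Section \ref{s:apriori}. A \emph{seed of size $\rho$} is a function $m\in C_c^\infty(-\rho,\rho)$ with $\|m''\|_2\le\varepsilon_0\rho^{1/2}$. It satisfies $\|m\|_1\le\rho^3$. A \emph{seed} is a seed of size $1$. Note that $m''$ may have arbitrarily large amplitude. For a solution of \eqref{e:trunc} put
$$B(R)=[-R,R]\times[0,R^4],\qquad I(R)=\iint_{B(R)}F(h_x)\,dx\,dt.$$
Let $R_\nu=\nu^{-1/1000}$. The solution \emph{generated} by a seed $m$ is the one with $h(0)=m''$ on the circle of length $2R_\nu^5$. For this solution we set
$$\Phi(m)=\int m\,dx-\E[1\wedge I(R_\nu)].$$
This is the mean of the remnant $Q$ described in the introduction.

\section{Non-uniqueness in law}\label{s:main}
\begin{theorem}\label{t:main}
Let $L>0$, $\beta\in\R$, $0<s<\frac12$ and $\varepsilon>0$. For every $h_0$ in a dense subset of $H^s_{per}$ there are energy martingale solutions $P^0$, $P^1$ of \eqref{e:main} starting at $h_0$, and times $t_k\downarrow0$, such that
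$$d_{TV}\bigl(P^0[\xi(t_k)\in\cdot\,],\,P^1[\xi(t_k)\in\cdot\,]\bigr)\ge1-\varepsilon\qquad\text{for all }k.$$
\end{theorem}

Fix $\gamma=10^{-7}(\frac12-s)$. The next two propositions hold for all $\nu$ that are sufficiently small in terms of $\gamma$. We call $p\in C_c^\infty(-\frac12,\frac12)$ a \emph{signal} if
$$\|p\|_{C^6}\le\nu,\qquad\|p''\|_2\ge\nu^{1+4\gamma}.$$

\begin{proposition}[Sensitivity]\label{p:sens}
If $N\ge1/\nu$, there are $m\in C_c^\infty(-\frac12,\frac12)$ and a signal $p$ such that
$$\|m''\|_2\le\varepsilon_0/2,\qquad\|m'''\|_\infty\le\nu^{-\gamma},\qquad|\Phi(m+p)-\Phi(m)|\ge\nu^\gamma.$$
\end{proposition}

Define $\tau$, $J$, $\ell$ and the points $x_j$ by
\begin{equation}\label{e:param}
\tau=\nu^{20\gamma},\qquad J=\lceil\nu^{-2000\gamma}\rceil,\qquad J\ell^3=\nu^{1-3\gamma},\qquad x_j=-\tfrac12+j/J.
\end{equation}
A star marks objects that belong to the parameters obtained from \eqref{e:scaling} with this $\ell$. Thus $\nu^{0.34}\le\ell\le\nu^{1/3}$, $\nu^2\le\nu_*\le\nu^{3/2}$, and $R_*=R_{\nu_*}$ satisfies $J\le R_*\le\nu^{-1/500}$.

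\begin{proposition}[Transfer]\label{p:transfer}
Let $g$ be smooth and periodic with $\|g'\|_\infty\le\nu^{-\gamma}$, and let $p$ be a signal. Let $n^0,n^1$ be seeds with $|\Phi_*(n^1)-\Phi_*(n^0)|\ge\frac12\nu_*^\gamma$. Then there are $q\in C_c^\infty(-1,1)$ with $\|q''\|_{H^1}\le\nu^{1/10}$, and bits $\sigma^i_j\in\{0,1\}$, such that the functions
\begin{equation}\label{e:w}
w^i=q+\sum_{j=1}^J\ell^2n^{\sigma_j^i}\Bigl(\frac{\cdot-x_j}\ell\Bigr),\qquad i=0,1,
\end{equation}
and the solutions $h^i$ starting at $g+(w^i)''$ have the following properties.
\begin{itemize}
\item[(a)] There is a number $c$ such that, w.o.p.,
$\bigl|\|p''\|_2^{-2}\langle h^i(\tau),p''\rangle-c-i\bigr|\le\frac14$ for $i=0,1$.
\item[(b)] On $B(R_*)$, the law of $h^i(x_j+\ell x,\ell^4t)-g(x_j)$ is within $O(\nu^\infty)$, in total variation, of the law of the starred solution generated by $n^{\sigma^i_j}$.
\item[(c)] If $\Lambda=2R_\nu^5$ and $g=m''$, with $m$ as in Proposition \ref{p:sens}, then the $m+w^i$ are seeds and $|\Phi(m+w^i)-\Phi(m+ip)|\le C\nu^{10\gamma}$.
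\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Step 1: finite cascades.} Let $g_0$ be smooth with zero mean. Rescale \eqref{e:main} by a small factor $\lambda$, so that the noise strength becomes $\nu_0=\lambda^{3/2}$ and the standing assumptions hold. Define $\nu_{k+1}=(\nu_k)_*$, and call the corresponding units \emph{level $k$}. Fix a depth $d$. Choose $N\ge d$ so large that the rescaled truncation parameter is at least $1/\nu_k$ at each level $k\le d$. Let $(m_k,p_k)$, $1\le k\le d$, be given by Proposition \ref{p:sens}, and let $p_0$ be any signal at level $0$.

Set $n^i_d=m_d+ip_d$. For $k=d-1,\dots,1$, apply Proposition \ref{p:transfer} to $m_k''$, $p_k$ and $n^0_{k+1},n^1_{k+1}$, and set $n_k^i=m_k+w^i_k$. By (c) these are seeds whose values of $\Phi$ differ by at least $\frac12\nu_k^\gamma$, so the induction continues. At level $0$ apply the proposition with $g=g_0(\lambda\,\cdot)$ and $p_0$.

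At each level $J\ell^{1/2-s}\nu^{-2\gamma}$ is bounded by a positive power of $\nu$. Hence \eqref{e:w} gives, by downward induction,
$$\|(w^i_k)''\|_{H^s}\le1,\qquad\|(n_k^i)''\|_{H^s}\le3\nu_k^{-\gamma},\qquad\|(w_k^1-w_k^0)''\|_2\le2^{k-d}.$$
In the original units we obtain data $h_0^{i,d}$ with
$$\|h_0^{i,d}-g_0\|_{H^s}\le C\lambda^{1/2-s},\qquad\|h_0^{1,d}-h_0^{0,d}\|_2\le2^{-d}.$$
Along a subsequence both converge in $L^2$ to the same $h_0$, which is as close to $g_0$ in $H^s$ as we wish. Let $h^{i,d}$ be the corresponding solutions of the truncated equations, with their means removed.

\emph{Step 2: the two solutions stay apart.} By (a), $w_k^0\ne w_k^1$, so at each level $\sigma^0_j\ne\sigma^1_j$ for some $j$. We follow such indices from level $0$ to a level $k<d$ by means of (b), and then use (a) at level $k$. Let $t_k$ be the time $\tau$ of level $k$ in the original units; it does not depend on $d$. We obtain a test function $\varphi_{k,d}$ with zero mean, bounded in $C^4$ uniformly in $d$, and a number $c_{k,d}$. For one value of $i$
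\begin{equation}\label{e:apart}
\langle h^{i,d}(t_k),\varphi_{k,d}\rangle\le c_{k,d}+\tfrac14,\qquad
\langle h^{1-i,d}(t_k),\varphi_{k,d}\rangle\ge c_{k,d}+\tfrac34 .
\end{equation}
Each inequality fails with probability at most $\sum_l\nu_l\le\varepsilon/2$, if $\lambda$ is small.

\emph{Step 3: the limit.} Let $V=h^{i,d}-Z$. Since $\int F(V_x)V_{xx}=0$, the energy in \textsf{[E3]} is constant if $2V_xZ_x+Z_x^2$ is replaced by $F(V_x+Z_x)-F(V_x)$, which is no larger in absolute value. By Gronwall's lemma and the equation, $V$ is bounded in $L^\infty L^2\cap L^2H^2\cap H^1H^{-3}$ on each finite time interval, in terms of $\sup|Z_x|$ and uniformly in $d$. So the laws of $(V,Z)$ are tight in $(C_tH^{-1}\cap L^2_tH^1)\times C_tC^1$.

By Skorokhod's theorem we may assume almost sure convergence along a subsequence. Then $V_{xx}$ converges weakly in $L^2_{t,x}$, and $F(V_x+Z_x)-F(V_x)$ converges strongly in $L^2_{t,x}$ to $2V_xZ_x+Z_x^2$. Also $F(V_x+Z_x)$ converges in $L^1_{t,x}$ to $(V_x+Z_x)^2$. After a further extraction, $V(r)$ converges almost surely in $L^2$ for $r=0$ and for almost every $r$. Thus \textsf{[E1]} and \textsf{[E2]} hold in the limit, and \textsf{[E3]} follows by lower semi-continuity. Call the limit laws $P^0$ and $P^1$.

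For fixed $k$ the numbers $c_{k,d}$ are bounded, by tightness. By a diagonal argument we may assume that $c_{k,d}$ and $\varphi_{k,d}$ converge and that the value of $i$ in \eqref{e:apart} is independent of $d$. The bounds on the probabilities in \eqref{e:apart} then pass to the limit.
\end{proof}

\subsection{Markov selections and the critical exponent}
\begin{cor}\label{c:markov}
There are at least two different almost sure Markov families $(P_x)_{x\in L^2_{per}}$ of energy martingale solutions to the equation of \cite{BFR}.
\end{cor}
\begin{proof}
By Theorem \ref{t:main} and uniqueness of the Laplace transform, there are $f\in C_b(H^{-4}_{per})$ and $\lambda>0$ such that $\mathcal J(P)=\E^P\int_0^\infty e^{-\lambda t}f(\xi(t))\,dt$ takes different values at $P^0$ and $P^1$. By \cite[Section 3]{BFR}, the sets of energy martingale solutions form an almost sure pre-Markov family with non-empty, compact, convex values. By \cite[Section 2.3]{FR}, the subsets on which $\mathcal J$ is maximal again form such a family, and every such family has an almost sure Markov selection. The selections obtained from $f$ and from $-f$ differ at $h_0$.
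\end{proof}

The following routine weak--strong uniqueness argument shows that the range of $s$ in Theorem \ref{t:main} is optimal.

\begin{proposition}\label{p:half}
If $P^0,P^1$ are energy martingale solutions starting at $h_0\in H^{1/2}_{per}$, then $d_{TV}(P^0|_{\mathcal B_t},P^1|_{\mathcal B_t})\to0$ as $t\to0$.
\end{proposition}
\begin{proof}
The function $e^{-t\partial_x^4}h_0$ lies in $L^\infty H^{1/2}\cap L^2H^{5/2}$. So its first derivative is in $L^5_{t,x}$ and its second derivative is in $L^{5/2}_{t,x}$. By \eqref{e:kernel} and the Hardy--Littlewood--Sobolev inequality, convolution with $\partial_x^3G$ maps $L^{5/2}_{t,x}$ to $L^5_{t,x}$. A contraction therefore gives a solution $\bar h=Z+\bar V$ with $\bar h_x\in L^5_{t,x}$ up to a time $T>0$, where $\bar h$ and $T$ are measurable functions of $Z$. By maximal regularity, $\bar V_{xx}\in L^{5/2}_{t,x}$.

For an energy solution, $\xi_x^2\in L^{5/3}_{t,x}$. Hence $V$ and $\bar V$ can be used as test functions in each other's equations. Together with \textsf{[E3]} and the energy equality for $\bar V$, this gives for $d=V-\bar V$
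$$\tfrac12\|d(t)\|_2^2+\int_0^t\|d_{xx}\|_2^2\le\int_0^t\bigl(\beta\|d_x\|_2^2-2\langle\bar h_xd_x,d_{xx}\rangle\bigr).$$
The last pairing is bounded by $C\|\bar h_x\|_5\|d\|_2^{2/5}\|d_{xx}\|_2^{8/5}$. By Gronwall's lemma, $\xi=\bar h$ on $[0,T]$. Since $Z$ has the same law under both measures, the distance in question is at most $P^0[T<t]$.
\end{proof}

\section{Passing a signal to a larger scale}\label{s:transfer}
\begin{proof}[Proof of Proposition \ref{p:transfer}]
Put $K=\nu^{-\gamma}$ and $r=\ell R_*^5$. Let $\Delta=\Phi_*(n^1)-\Phi_*(n^0)$ and $\bar\Phi=\frac12(\Phi_*(n^0)+\Phi_*(n^1))$.

\emph{Step 1: the choice of $q$ and of the bits.} Take $\zeta_1\in C_c^\infty(\frac14,\frac34)$ with integral $1$, and $\zeta_2\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $q=q_1+q_2$, where
\begin{align*}
q_1(x)&=-\ell^3\bar\Phi\sum_jJ\zeta_1(J(x-x_j)),\\
q_2(x)&=-\sum_j\zeta_2\Bigl(\frac{x-x_j}r\Bigr)\int_{x_j}^x(x-y)\bigl(g(y)-g(x_j)\bigr)\,dy.
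\end{align*}
Then $g+q''$ equals $g(x_j)$ on $|x-x_j|\le r$, and its slope is $O(K)$. Moreover,
$$\|q''\|_{H^1}\le C\ell^3J^4+CK(Jr)^{1/2}\le\nu^{1/10},\qquad\|q_2\|_1\le CJKr^4\le\ell^3.$$
Since $|\int_{x_{j-1}}^{x_j}p|\le\nu/J\le\ell^3|\Delta|/2$, we can choose the bits one after another so that
\begin{equation}\label{e:bits}
\Bigl|\ell^3\Delta\sum_{j\le k}(\sigma^i_j-\tfrac12)-i\int_{-\infty}^{x_k}p\Bigr|\le\ell^3|\Delta|\qquad\text{for all }k.
\end{equation}

\emph{Step 2: the law of large numbers.} Fix $i$ and write $h=h^i$. Let $B_j=(x_j,0)+B(\ell R_*)$ and
$$Q_j=\int n^{\sigma^i_j}-\ell^{-3}\iint_{B_j}F(h_x).$$
Lemma \ref{l:local}, applied in the starred units, gives (b). Together with Corollary \ref{c:apriori} it also shows that, up to $O(\nu^\infty)$ in total variation, the $Q_j$ are independent, bounded by $2$, and have means $\bar\Phi+(\sigma_j^i-\frac12)\Delta$. By Hoeffding's inequality and \eqref{e:bits}, w.o.p.,
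\begin{equation}\label{e:lln}
\Bigl|\ell^3\sum_{j\le k}(Q_j-\bar\Phi)-i\int_{-\infty}^{x_k}p\Bigr|\le C\ell^3J^{2/3}\qquad\text{for all }k.
\end{equation}

Consider the signed space-time measure
$$\mu=(w^i-ip)\,dx\,\delta_0(dt)-\sum_j\mathbf 1_{B_j}F(h_x)\,dx\,dt.$$
Its total variation is $O(J\ell^3)$. Let $\varphi$ be a test function on $[-1,1]\times[0,(\ell R_*)^4]$. Replacing $\varphi$ by $\varphi(x_j,0)$ in the terms attached to $x_j$, and dropping $q_2$, changes $\int\varphi\,d\mu$ by $O(\ell^3\|\varphi\|_{C^1})$. Summation by parts and \eqref{e:lln} therefore give $|\int\varphi\,d\mu|\le C\ell^3J^{2/3}\|\varphi\|_{C^1}$.

Let $t_1=J^{-1/8}\le\tau/2$ and $\delta=J^{31/32}\ell^3$. By \eqref{e:kernel}, for $t_1\le t\le1$ and $k=2,3$, the $L^1$ and $L^2$ norms of $(\partial_x^kG*\mu)(t)$ are at most $Ct_1^{-2}\ell^3J^{2/3}\le C\delta$. For $t\le t_1$ we use the total variation of $\mu$, and note that $t_1^{1/4}J\ell^3=\delta$. Thus
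\begin{equation}\label{e:lin}
\int_0^\tau\|\partial_x^3G*\mu\|_1\,dt+\int_{\tau/2}^\tau\|\partial_x^2G*\mu\|_2\,dt\le C\delta.
\end{equation}

\emph{Step 3: comparison with the solution from $g+ip''$.} Call this solution $\bar h^i$, and drive it by the same noise. Then $v=h-\bar h^i$ satisfies
$$v=\partial_x^2G*(\mu-E),\qquad E=\mathbf 1_{(\bigcup B_j)^c}F(h_x)-F(\bar h^i_x).$$
Let $\varrho=\operatorname{dist}(x,\{x_j\})+t^{1/4}$. For $t\le\tau$ we have $|\bar h^i_x|\le CK$ w.o.p. Lemma \ref{l:apriori}, in the starred units, gives $|h_x|\le C(K+\ell^2\varrho^{-3})$ outside the boxes $B_j$. There, consequently, $|E|\le CK|v_x|+C\ell^4\varrho^{-6}$. With norms in space-time over $[0,\tau]$,
$$\|E\|_1\le CK\|v_x\|_1+CJ\ell^3/R_*+CJK^2(\ell R_*)^5\le CK\|v_x\|_1+C\ell^3.$$
On the other hand $\|v_x\|_1\le C\delta+C\tau^{1/4}\|E\|_1$, by \eqref{e:lin}. Since $K\tau^{1/4}$ is small, $\|E\|_1\le CK\delta$.

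Now $\|\partial_x^2G_t\|_2\le Ct^{-5/8}$ is integrable, so $\int_{\tau/2}^\tau\|v\|_2\,dt\le CK\delta$. On $[\tau/2,\tau]$ both slopes are $O(K)$. The short time estimates and \eqref{e:param} give, w.o.p.,
\begin{equation}\label{e:close}
\|h^i(\tau)-\bar h^i(\tau)\|_2\le CK\delta/\tau\le\nu\tau.
\end{equation}

\emph{Step 4: conclusion.} Let $h^{\rm det}$ be the solution from $g$ without noise. By \eqref{e:noise} and the short time estimates, w.o.p.,
$$\|\bar h^i(\tau)-h^{\rm det}(\tau)-ip''\|_\infty\le C\nu^{1-\gamma}\tau^{3/8}\le\nu^{1+6\gamma}.$$
Since $\|p''\|_2\ge\nu^{1+4\gamma}$, this and \eqref{e:close} prove (a).

In the situation of (c), $\|(w^i)''\|_2\le\nu^{1/10}+J\ell^{1/2}$, so $m+w^i$ is a seed. By \eqref{e:close}, Lemma \ref{l:lip} and the Markov property, the laws of $h^i$ and $\bar h^i$ after time $2\tau$ are within $C\tau^{1/2}$ in total variation. By Corollary \ref{c:apriori}, the times before $2\tau$ contribute $O(\tau^{1/2})$ to $I(R_\nu)$. Finally $\|w^i-ip\|_1\le CJ\ell^3$. This proves (c).
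\end{proof}

\section{Sensitivity at the level of the noise}\label{s:sens}
Without noise, truncation and the term in $\beta$, the function $h=m_{xx}$ solves the equation if
$$\cN(m):=m_t+m_{xxxx}+m_{xxx}^2=0.$$

\begin{definition}
A \emph{link of accuracy $\delta$} from $m$ to $\hat m$ is one of the following:
\begin{itemize}
\item a \emph{jump}, meaning that $\|m-\hat m\|_{C^3}\le\delta$;
\item an \emph{arc}, that is, a smooth function on $\R\times[0,t_0]$ with initial value $m$, final value $\hat m$, and $|\cN|\le\delta$.
\end{itemize}
A \emph{chain} is a finite sequence of smooth functions in which consecutive terms are joined by a link, in one direction or the other.
\end{definition}

\begin{proposition}\label{p:chain}
For every $S$ and all sufficiently large $A$ there is a chain with at most $A$ links of accuracy $A^{-S}$, with the following properties. Its arcs last at most one unit of time. All its terms, and all time slices of its arcs, are seeds with $|m'''|\le A$. For some $\rho\in[1/A,1]$, one end $m_-$ satisfies $\int m_-\le-4\rho^3$, and the other end $m_+$ is a seed of size $\rho$.
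\end{proposition}

This is proved in the next section.

\begin{proof}[Proof of Proposition \ref{p:sens}]
Let $A=\nu^{-\gamma/C_1}$, where $C_1$ is a large absolute constant. All other exponents of $A$ below are independent of $C_1$. Put $R=A^{20}$, $D=R^5$ and $\lambda=8D$. We apply \eqref{e:scaling} with $\ell=1/\lambda$. The noise strength becomes $\nu_1=\lambda^{-3/2}\nu$, the circle has length $2\lambda R_\nu^5$, and the truncation parameter exceeds $A^2$. In these units define
$$\Psi(h_0)=\E[1\wedge I(R)],\qquad\Phi_1(m)=\int m-\Psi(m''),$$
where the solution starts at $h_0$. Take the chain of Proposition \ref{p:chain} with $S=2C_1/\gamma$, so that its accuracy is better than $\nu_1$.

\emph{Step 1: a sensitive link.} We have $\Phi_1(m_-)\le-4\rho^3$, while $\Phi_1(m_+)\ge-2\rho^3$ by Corollary \ref{c:apriori}. Cut the arcs into pieces that last at most $A^{-5}$. There are then at most $2A^6$ links. So one of them, from $m$ to $\hat m$ say, has
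$$|\Phi_1(m)-\Phi_1(\hat m)|\ge A^{-9}.$$
Let $t_0$ be its duration, with $t_0=0$ for a jump, and let $h$ start at $m''$.

By \eqref{e:noise} and the short time estimates, $h$ stays w.o.p.\ within $CA\nu_1$, in $C^1$, of the second derivative of the arc. Here the residual of the arc and the term in $\beta$ are treated as forces. Integrating $\cN$ over the arc, we find that w.o.p.
$$h(t_0)=\hat m''+e,\qquad\|e\|_{C^1}\le CA\nu_1,\qquad\int_0^{t_0}\!\!\int_{-R}^RF(h_x)=\int(m-\hat m)+O(\nu^{1/2}).$$
This also holds for a jump. By Corollary \ref{c:apriori}, extending the time interval in $I(R)$ by $t_0$ costs $O(1/R)$. The Markov property gives
$$\Phi_1(m)=\int\hat m-\E\Psi(\hat m''+e)+O(1/R).$$
Hence there is a deterministic $e$ with $\|e\|_{C^1}\le CA\nu_1$ and $|\Psi(\hat m''+e)-\Psi(\hat m'')|\ge A^{-9}/2$.

\emph{Step 2: localising and smoothing $e$.} With $\zeta_2$ as in Section \ref{s:transfer}, let
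$$p_1(x)=\zeta_2(x/D)\int_0^x(x-y)e(y)\,dy.$$
Then $p_1''=e$ on $[-D,D]$ and $\|p_1\|_{C^3}\le CA^{201}\nu_1$. By Lemma \ref{l:local}, replacing $e$ by $p_1''$ changes $\Psi$ by $O(\nu^\infty)$.

For data as in Corollary \ref{c:apriori} with slopes at most $K$, that corollary and Lemma \ref{l:lip} give, for $t\le cK^{-4}$,
\begin{equation}\label{e:lipPsi}
|\Psi(h_0)-\Psi(\tilde h_0)|\le Ct^{1/2}+Ct^{-1/2}\nu_1^{-1}\|h_0-\tilde h_0\|_2+O(\nu^\infty).
\end{equation}
Let $p_2$ be a mollification of $p_1$ at scale $A^{-300}$. Using \eqref{e:lipPsi} with $t=A^{-20}$, we obtain
$$|\Psi(\hat m''+p_2'')-\Psi(\hat m'')|\ge A^{-9}/3,\qquad\|p_2\|_{C^6}\le A^C\nu_1.$$

\emph{Step 3: return to the original units.} For these two data, Corollary \ref{c:apriori} shows that w.o.p.\ $I(\lambda R_\nu)\le1$ and $I(\lambda R_\nu)-I(R)\le C/R$. The functions $\lambda^{-2}\hat m(\lambda\,\cdot)$ and $\lambda^{-2}(\hat m+p_2)(\lambda\,\cdot)$ are supported in $(-\frac12,\frac12)$. Their second derivatives are small in $L^2$, and their third derivatives are at most $A^C$. They differ by at most $A^C\nu$ in $C^6$, and their values of $\Phi$ differ by at least $A^{-C}$.

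Divide the segment between them into $\lceil A^C\rceil$ equal parts. One part, with ends $m$ and $m+p$, has $\|p\|_{C^6}\le\nu$ and $|\Phi(m+p)-\Phi(m)|\ge A^{-3C}\ge\nu^\gamma$, provided that $C_1$ is large. The bound \eqref{e:lipPsi} also holds in the original units, with $R_\nu$ and $\nu$ in place of $R$ and $\nu_1$. With $t=\nu^{5\gamma}$ it shows that $\|p''\|_2\ge\nu^{1+4\gamma}$.
\end{proof}

\section{Chains of approximate solutions}\label{s:chain}
This section is deterministic. The number $S$ is arbitrary but fixed, and $a$ is a large parameter. We write $f\lesssim g$ if $|f|\le C(\log a)^Cg$. Here $C$ may depend on $S$, on the order of the derivatives involved and on the constants in the hypotheses. A quantity is \emph{negligible} if it can be made smaller than any prescribed power of $1/a$.

We write $m\sim\hat m$ if these functions are joined by a chain of accuracy $a^{-S}$ in which the number of links, the durations, the supports and the $C^3$ norms are bounded by $a^{C_0}$. The exponent $C_0$ may increase from one lemma to the next, but it is absolute. In particular \emph{it does not depend on $S$}. The functions $m$ in the lemmas are smooth and supported in $[-4a,4a]$, and $u=m'''$.

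\begin{lemma}[Taylor arcs]\label{l:taylor}
Let $a^{-1/2}\le r\le1$ and $\partial_x^ku\lesssim ar^{-k}$ for all $k$. The time derivatives computed formally from $\cN(m)=0$ satisfy
$$\partial_x^k\partial_t^im\lesssim ar^{3-k}(a/r^3)^i,\qquad i\ge1.$$
For $|t|\le a^{-1/400}r^3/a$, their Taylor polynomial of sufficiently high degree has negligible residual.
\end{lemma}
\begin{proof}
The bound follows by induction on $i$ from Leibniz's rule, since $r^{-4}\le a/r^3$. The residual of the polynomial of degree $d$ is $\lesssim a^2(|t|a/r^3)^d$.
\end{proof}

\subsection{Moves on a steep slope}
\begin{lemma}[Amplification lemma]\label{l:amp}
Suppose that $\partial_x^ku\lesssim a^{1+k/2}$ for all $k$, that $|u(x_0)|\ge a^{0.95}$, and that
$$\partial_x^k\bigl(u/u(x_0)-1\bigr)\lesssim a^{-1/4+k/2}\qquad\text{for }|x-x_0|\le3a^{-1/2}\text{ and all }k.$$
Let $\psi$ be supported in $[-1,1]$, with all derivatives $\lesssim1$. Then
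$$m\sim m+a^{-3}\psi\bigl(a^{1/2}(\cdot-x_0)\bigr).$$
\end{lemma}
\begin{proof}
We construct two arcs with almost the same initial value. Each carries a short wave that dissipates. On one of them a modulation grows from negligible size, and this changes the remnant of the wave.

\emph{Step 1: scales.} By reflection we may assume $u(x_0)>0$. Put
$$\epsilon=a^{-1/100},\qquad\Gamma=(\log a)^2,\qquad M=\Gamma\epsilon^{-2},\qquad\omega=u(x_0)/M\in[a^{0.92},a].$$
Use the variables $y=\omega(x-x_0)$ and $s=\omega^4t$, and multiply $m$ by $\omega^2$. This preserves the equation. Let $z=\mu y$, with $\mu=a^{1/2}/\omega\le\epsilon^{10}$.

Let $\bar m$ be the Taylor arc on $0\le s\le\Gamma$ that ends at $m$. For $|z|\le3$ we have $\bar m_{yyy}=M(1+b)$, where $b$ and all its derivatives in $(z,s)$ are $\lesssim\epsilon^{10}$. We look for arcs $\bar m+M\epsilon f$, where $f$ depends on $z$, $s$ and the phases
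$$\theta=y+2Ms,\qquad\vartheta=q\epsilon(y+6Ms),\qquad q=6^{-1/2}.$$
With $\partial=\partial_\theta+q\epsilon\partial_\vartheta+\mu\partial_z$, the equation for $f$ is
\begin{equation}\label{e:f}
(\partial_s+2M\partial_\theta+6Mq\epsilon\partial_\vartheta)f+\partial^4f+2M(1+b)\partial^3f+M\epsilon(\partial^3f)^2=0.
\end{equation}

\emph{Step 2: the formal series.} We solve \eqref{e:f} in formal powers of $\epsilon$ and of a second parameter $\delta$. We substitute $M=\Gamma\epsilon^{-2}$, $\mu=\epsilon^{10}\hat\mu$ and $b=\epsilon^{10}\hat b$, and treat $\Gamma$, $\hat\mu$, $\hat b$ as coefficients. Write
$$f=f^{I}+\epsilon f^{II}+f^{O}+\epsilon^{-1}\bar f.$$
The four terms contain the Fourier modes $e^{i(j\theta+l\vartheta)}$ with $|j|=1$, with $|j|\ge2$, with $j=0\ne l$, and with $j=l=0$, respectively. Let $\langle\cdot\rangle$ be the average over both phases, and write $\partial_\theta^3f^I=\alpha e^{i\theta}+\text{c.c.}$

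For $\mu=b=0$, the linear terms of \eqref{e:f} that contain $M$ have the symbol $iM(2j+6q\epsilon l-2(j+q\epsilon l)^3)$. Projecting on the last three groups of modes gives
\begin{align}
2(\partial_\theta+\partial_\theta^3)f^{II}+(\alpha^2e^{2i\theta}+\text{c.c.})&=O(\epsilon),\label{e:II}\\
6q\partial_\vartheta f^O+2|\alpha|^2-2\langle|\alpha|^2\rangle&=O(\epsilon),\label{e:O}\\
\partial_s\bar f+\Gamma\langle(\partial^3f)^2\rangle&=O(\epsilon^8).\label{e:mean}
\end{align}
Here $O(\epsilon^k)$ stands for $\epsilon^k$ times an expression that is polynomial in $\epsilon$, the unknowns and their derivatives. From \eqref{e:II},
$$\partial_\theta^3f^{II}=-\tfrac23\alpha^2e^{2i\theta}+\text{c.c.}+O(\epsilon).$$
The modes with $j=1$ then give the damped focusing Schr\"odinger equation
\begin{equation}\label{e:nls}
\alpha_s+\alpha+i\Gamma\bigl(\alpha_{\vartheta\vartheta}+\tfrac43|\alpha|^2\alpha\bigr)=O(\epsilon).
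\end{equation}

Let $\zeta\in C_c^\infty(-3,3)$ equal $1$ on $[-2,2]$. As leading term we take
$$\alpha_0=\tfrac{\sqrt3}2\zeta(z)e^{-s+i\phi},\qquad\phi=\tfrac12\Gamma\zeta(z)^2e^{-2s}.$$
For a perturbation $e^{-s+i\phi}(X+iY)$, the linearisation of \eqref{e:nls} is
\begin{equation}\label{e:XY}
X_s=\Gamma Y_{\vartheta\vartheta},\qquad Y_s=-\Gamma(X_{\vartheta\vartheta}+2\zeta^2e^{-2s}X).
\end{equation}
On the mode $l=0$, its propagator and the $z$-derivatives of the propagator are $\lesssim1$. Modes $l\ne0$ will occur only where $\zeta=1$. There $X_{ss}=\Gamma^2U_lX$, with $U_l=l^2(2e^{-2s}-l^2)$. This coefficient is positive only if $|l|=1$ and $s<s_0=\frac12\log2$.

With $k=(1+\Gamma^2|U_l|)^{1/2}$, the logarithmic derivative of $k^2X^2+X_s^2$ is at most
$$2\Gamma(U_l)_+^{1/2}+1/k+2|k_s|/k.$$
The last two terms have integral $O(\log\Gamma)$ over $[0,\Gamma]$. So on each mode the propagator from $s'$ to $s\ge s'$ is $\lesssim W(s)/W(s')$, where
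$$W(s)=\exp\Bigl(-\Gamma\int_s^\infty(U_1)_+^{1/2}\Bigr).$$
The weight $W\le1$ is non-decreasing, and both $W(0)$ and $e^{-\Gamma}$ are negligible.

Let $(X_1,Y_1)$ be the solution for $l=1$ with $X_1'(0)=\Gamma X_1(0)$ and $X_1(s_0)=1$. Since $U_1$ decreases, the Riccati equation for $X_1'/X_1$ gives $\Gamma U_1^{1/2}\le X_1'/X_1\le\Gamma$ on $[0,s_0]$. Hence $X_1,Y_1\lesssim W$ on $[0,\Gamma]$, and $X_1\ge1/e$ on $[s_0-1/\Gamma,s_0]$. Thus
\begin{equation}\label{e:c}
c_a:=\tfrac56\Gamma^2\int_0^\Gamma e^{-2s}(X_1^2+Y_1^2)\,ds\qquad\text{satisfies}\qquad1\le c_a\lesssim1 .
\end{equation}

Let $\chi(z)$ and $\pi(z)$ be supported in $[-2,2]$, with all derivatives $\lesssim1$. We take
$$\chi e^{-s+i\phi}(X_1+iY_1)\cos\vartheta$$
as the coefficient of $\epsilon^0\delta^1$ in $\alpha$. The remaining coefficients, of $\epsilon^k\delta^n$, are found by induction on $k+n$. That of $\alpha$ solves \eqref{e:XY} with a source given by earlier coefficients, and with zero value at $s=0$. Those of $f^{II}$, $f^O$ and $\bar f$ then follow from \eqref{e:II}--\eqref{e:mean}. For $n\ge1$ we give $\bar f$ zero initial value. For $n=0$ we prescribe its value at $s=\Gamma$: the function $\pi/M$ if $k=0$, and zero otherwise.

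By induction, the coefficient of $\epsilon^k\delta^n$ has the following properties.
\begin{itemize}
\item It is a trigonometric polynomial in the phases, with $|l|\le n$ and $l\equiv n\pmod2$.
\item It is supported in $\operatorname{supp}\zeta$, and in $\operatorname{supp}\chi$ if $n\ge1$.
\item It is $\lesssim e^{-s}W^{\min(n,1)}$ with all its derivatives, except that the factor $e^{-s}$ is absent for $\bar f$.
\end{itemize}
Indeed, the sources inherit these properties, because an oscillating mode of a product has at least one oscillating factor. Duhamel's formula and the bound on the propagator lose only powers of $\Gamma$.

For $0\le\delta\le\epsilon^3$, truncating the series at high order therefore gives an arc with negligible residual. Up to negligible errors, its initial value is that of the arc with $\delta=0$, and the oscillating modes of both arcs vanish at $s=\Gamma$. We conclude that
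\begin{equation}\label{e:move}
m+\pi\sim m+\pi+\Pi,
\end{equation}
where $\Pi$ is the part of $M\bar f(\cdot,\Gamma)$ with $n\ge1$.

\emph{Step 3: the remnant.} We claim that, with all $z$-derivatives,
\begin{equation}\label{e:Pi}
\Pi-c_a\delta^2\chi^2\lesssim\epsilon\delta^2.
\end{equation}
Odd $n$ do not contribute to $\Pi$, and the terms with $n\ge4$ are $\lesssim M\delta^4\lesssim\epsilon\delta^2$. Let $g=\partial^3f$, and write $\av{\cdot}$ for the coefficient of $\delta^2$ in $\int_0^\Gamma\langle\cdot\rangle\,ds$. By \eqref{e:mean}, the coefficient of $\delta^2$ in $\Pi$ is $-\Gamma^2\epsilon^{-2}\av{g^2}+O(\epsilon^6)$.

We need $\av{g^2}$ only up to order $\epsilon^2$, so we may set $\mu=b=0$. Then \eqref{e:f} has the exact balance laws
$$\frac d{ds}\bigl\langle\tfrac12(\partial^2f)^2\bigr\rangle=-\bigl\langle(\partial g)^2\bigr\rangle,\qquad
\frac d{ds}\bigl\langle\tfrac12g^2+\tfrac\epsilon6g^3\bigr\rangle=-\bigl\langle(1+\epsilon g)(\partial^2g)^2\bigr\rangle.$$
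The coefficients of $\delta^2$ in the differentiated quantities are negligible at $s=0$ and at $s=\Gamma$. Hence $\av{(\partial g)^2}$ and $\av{(1+\epsilon g)(\partial^2g)^2}$ are negligible. Up to negligible errors, therefore,
$$\av{g^2}=\av{(g+\partial^2g)^2+\epsilon g(\partial^2g)^2}.$$
Now $g=\partial^3f^I-\frac23\epsilon(\alpha^2e^{2i\theta}+\text{c.c.})+O(\epsilon^2)$. This gives
\begin{align*}
\langle(g+\partial^2g)^2\rangle&=\epsilon^2\bigl\langle\tfrac43|\alpha_\vartheta|^2+8|\alpha|^4\bigr\rangle+O(\epsilon^3),\\
\epsilon\langle g(\partial^2g)^2\rangle&=-12\epsilon^2\langle|\alpha|^4\rangle+O(\epsilon^3).
\end{align*}
Equation \eqref{e:nls} provides a third balance law,
$$\frac d{ds}\bigl\langle|\alpha_\vartheta|^2-\tfrac23|\alpha|^4\bigr\rangle=-2\bigl\langle|\alpha_\vartheta|^2-\tfrac43|\alpha|^4\bigr\rangle+O(\epsilon),$$
so that $\av{|\alpha|^4}=\frac34\av{|\alpha_\vartheta|^2}+O(\epsilon)$. Altogether
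$$\av{g^2}=-\tfrac53\epsilon^2\av{|\alpha_\vartheta|^2}+O(\epsilon^3)=-\epsilon^2\Gamma^{-2}c_a\chi^2+O(\epsilon^3),$$
by \eqref{e:c}. This proves \eqref{e:Pi}.

\emph{Step 4: removing the error.} In the present units the required increment is $\pi_*=\omega^2a^{-3}\psi\lesssim a^{-1}$. Suppose that
$$m\sim m+\pi_1,\qquad m+\pi_*\sim m+\pi_2,\qquad\pi_2-\pi_1=c_a\delta^2\varpi,$$
where $\delta\le\epsilon^3$ and all derivatives of $\varpi$ are $\lesssim1$. Initially this holds with $\pi_1=0$, $\pi_2=\pi_*$ and $\delta=a^{-1/2}$.

Choose a cut-off $\chi_0$ equal to $1$ on $\operatorname{supp}\varpi$. Apply \eqref{e:move} to $\pi_1$ with $\chi=\chi_0+\varpi/4$, and to $\pi_2$ with $\chi=\chi_0-\varpi/4$. The squares of these two functions differ by $\varpi$. By \eqref{e:Pi}, the new pair satisfies the same assumptions with $\epsilon\delta^2$ in place of $\delta^2$. After a number of steps that depends only on $S$, the remaining difference is a jump. The cut-offs can be taken from a fixed nested sequence supported in $(-2,2)$.
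\end{proof}

\begin{cor}\label{c:steep}
Let $r=a^{-1/100}$. Suppose that $\partial_x^ku\lesssim ar^{-k}$ and $\partial_x^kp\lesssim a^{1/2}r^{-k}$ for all $k$, and that $p$ is supported in $[-2,2]\cap\{|u|\ge a^{0.98}\}$. Then $m\sim m+p$.
\end{cor}
\begin{proof}
Write $p=\sum p_i$ with a partition of unity at scale $a^{-1/2}$, and let $n=\lceil a^4\rceil$. Add the functions $p_i/n$ one at a time, running $n$ times through all $i$. Each intermediate function has the form $m+\frac knp+\frac1n\sum_{i<i_0}p_i$, and Lemma \ref{l:amp} applies to each addition.
\end{proof}

\subsection{Moves across hills and valleys}
Near a zero of the slope the previous construction is not available. There we use the time evolution itself.

\begin{lemma}\label{l:critical}
Fix a smooth $g_0$ on $[-2,2]$ such that the zeros of $g_0'''$ lie in $(-1,1)$ and $g_0^{(4)}g_0^{(5)}\ne0$ at each of them. Let $g=g_0$ on $[-2,2]$, and let $p$ be supported in $[-\frac32,\frac32]$. If $g$, $p$ and each of their derivatives are bounded independently of $a$, then $ag\sim ag+p$.
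\end{lemma}
\begin{proof}
Write $m=a\mathsf m$ and use the time $s=at$. The equation becomes
$$\mathsf m_s+a^{-1}\mathsf m_{xxxx}+\mathsf m_{xxx}^2=0.$$
Let $r=a^{-1/100}$ and $\sigma=r^{1/4}$. Let $\mathsf m^0,\mathsf m^1$ be the Taylor arcs on $0\le s\le\sigma$ that start at $g$ and $g+p/a$. Their difference is supported in $\operatorname{supp}p$, and is $O(1/a)$ with all its derivatives. It is enough to prove that $a\mathsf m^0(0)\sim a\mathsf m^1(\sigma)$.

The zeros of $U=\mathsf m^0_{xxx}$ in $[-2,2]$ form finitely many smooth curves $x=x_i(s)$. On them $U_x$ is bounded away from zero, and so is $\dot x_i=6U_{xx}+o(1)$.

\emph{Step 1: an interpolation that solves the equation near the zeros.} Write $f\in\cS(\lambda)$ if $\partial_s^j\partial_x^kf\lesssim\lambda\sigma^{-j-k}$ for all $j,k$. Let
$$\tilde{\mathsf m}=\mathsf m^0+\chi(s/\sigma)(\mathsf m^1-\mathsf m^0),$$
where $\chi$ passes from $0$ to $1$ on $[\frac13,\frac23]$. Up to a negligible term, its residual is in $\cS(a^{-1}\sigma^{-1})$ and is supported in $|x|\le\frac32$, $\sigma/3\le s\le2\sigma/3$.

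Near one of the curves put $z=x-x_i(s)$, $|z|\le\sigma$, and consider
$$\mathcal L=\partial_s-\dot x_i\partial_z+2U\partial_z^3.$$
Given $f\in\cS(\lambda)$ and an integer $d$, there is a polynomial $n=\sum n_j(s)z^j\in\cS(\lambda)$ such that $\mathcal Ln+f$ vanishes to order $d$ at $z=0$. To see this, set $n_0=n_2=0$. The constant term of $\mathcal Ln$ is $-\dot x_in_1$, which determines $n_1$. For $j\ge1$ the coefficient of $z^j$ is
$$2U_x(x_i(s),s)\,j(j+1)(j+2)\,n_{j+2}$$
plus terms in $\dot n_j$ and $n_1,\dots,n_{j+1}$, which determines $n_{j+2}$. No integration in time is involved, so $n$ has the same time support as $f$.

Take for $f$ the residual, and add $n$ to $\tilde{\mathsf m}$. The new residual is the sum of $\mathcal Ln+f\in\cS(\lambda\sigma^{-3})$ and
$$a^{-1}n_{zzzz}+2(\tilde{\mathsf m}-\mathsf m^0)_{zzz}n_{zzz}+n_{zzz}^2\in\cS(\lambda a^{-1}\sigma^{-7}).$$
Since $r/\sigma=\sigma^3$, the first term is negligible on $|z|\le4r$ when $d$ is large. The second is smaller than $f$ by a fixed power of $a$, and we repeat the construction for it finitely many times. Finally we cut off the corrections at $|z|\approx\sigma$.

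This gives a function $\bar{\mathsf m}$ from $\mathsf m^0(0)$ to $\mathsf m^1(\sigma)$, with $\bar{\mathsf m}-\mathsf m^0\in\cS(a^{-1}\sigma^{-1})$. Its residual is negligible, with any prescribed number of derivatives, where $|x|\ge\frac32$ or $|x-x_i(s)|\le4r$ for some $i$.

\emph{Step 2: following the interpolation.} Divide $[0,\sigma]$ into at most $a$ steps of length $\Delta\le a^{-1/2}$. For the step that starts at $s_1$, let $\hat{\mathsf m}$ be the Taylor arc from $\bar{\mathsf m}(s_1)$, and put
$$p_1=a\bigl(\bar{\mathsf m}(s_1+\Delta)-\hat{\mathsf m}(\Delta)\bigr).$$
Then $\partial_x^kp_1\lesssim a^{1/2}\sigma^{-k}$.

On the set where $|x|\ge\frac32$ or $|x-x_i(s_1)|\le3r$ for some $i$, the time derivatives of $\bar{\mathsf m}$ at $s_1$ agree with the formal ones up to negligible errors. By Taylor's formula, $p_1$ is negligible in $C^3$ on this set. So, up to a jump, we may cut $p_1$ off at scale $r$, to a function supported in $[-2,2]$ at distance at least $2r$ from the zeros. There $|a\hat{\mathsf m}'''(\Delta)|\ge car\ge a^{0.98}$. Corollary \ref{c:steep} gives
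$$a\bar{\mathsf m}(s_1)\sim a\hat{\mathsf m}(\Delta)\sim a\bar{\mathsf m}(s_1+\Delta).\qedhere$$
\end{proof}

\subsection{The proof of Proposition \ref{p:chain}}
Choose a smooth $g_0<0$ on $\R$ with $g_0=-|x|^{-10}$ for $|x|\ge1$, such that $g_0^{(4)}g_0^{(5)}\ne0$ at the zeros of $g_0'''$. This last condition is generic, by transversality. Let $\zeta\in C_c^\infty(-4,4)$ be non-negative and equal to $1$ on $[-3,3]$. For large $H$ consider
$$m_\lambda(x)=H^{13}\lambda^{-10}g_0(x/\lambda)\,\zeta(x/H),\qquad1\le\lambda\le H.$$
For $|x|\ge\lambda$ this function does not depend on $\lambda$. After rescaling,
$$\lambda^{-2}m_\lambda(\lambda x)=a\,g_0(x)\,\zeta(\lambda x/H),\qquad a=H^{13}\lambda^{-12}\in[H,H^{13}].$$
In these units, replacing $m_\lambda$ by $m_{\lambda'}$, with $\lambda\le\lambda'\le\lambda(1+1/a)$, adds a function $p$ as in Lemma \ref{l:critical}.

Hence $m_1$ and $m_H$ are joined by a chain whose accuracy is any prescribed power of $1/H$. Its number of links, durations, supports and $C^3$ norms are at most $H^C$, with $C$ absolute. At one end, $\int m_1\le-cH^{13}$. At the other, $\|m_H''\|_2^2\le CH^3$, so $m_H$ is a seed of size $H^4$.

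Now apply $m\mapsto\ell^2m(x/\ell,t/\ell^4)$ with $\ell=H^{-C'}$. For a large absolute $C'$, all functions in the chain become seeds and all durations become at most $1$. With $\rho=\ell H^4$, the ends have the required properties, because $cH^{13}\ge4H^{12}$. It remains to put $A=H^{C''}$, for a large absolute $C''$.\qed

\section{A priori estimates}\label{s:apriori}
We show that the solution is tame away from a bounded neighbourhood of each seed, whatever happens inside. Let $(x_j)$ be a periodic set of points at mutual distances at least $2$. Consider \eqref{e:trunc} with a periodic initial condition
\begin{equation}\label{e:data}
h(0)=g+\sum_jm_j''(\cdot-x_j),\qquad g\in C^1,\quad m_j\text{ seeds}.
\end{equation}
Write $h=z+v$, with $z=G_t*g+Z^\nu$. Put $\varrho_j=|x-x_j|+t^{1/4}$ and $\varrho=\min_j\varrho_j$.

\begin{lemma}\label{l:apriori}
Let $\varepsilon_0$ be small enough. Suppose that $T\ge8^4$, $\beta^2T\le1$, and $|z_x|\le\kappa\le\varepsilon_0T^{-1/4}$ on $[0,T]$. Then, with an absolute constant $C$,
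\begin{align}
\int_0^t\!\!\int_{|x-x_0|\le8}h_x^2&\le C\varepsilon_0^2t^{1/2}&&\text{for all }x_0\text{ and }t\le8^4,\label{e:ap1}\\
|h_x|&\le C(\kappa+\varepsilon_0\varrho^{-3})&&\text{where }\varrho\ge5\text{ and }t\le T.\label{e:ap2}
\end{align}
\end{lemma}
\begin{proof}
\emph{Step 1: local energy.} We have $v_t+v_{xxxx}+\beta v_{xx}+F(h_x)_{xx}=0$. Test this with $\phi(v-c)$, where $\phi$ is the fourth power of a cut-off at unit scale and $c$ is a constant. We use $|F(h_x)-F(v_x)|\le\kappa(2|v_x|+\kappa)$, and write $F(v_x)v_{xx}$ as the derivative of a function bounded by $|v_x|^3$. This gives
\begin{multline}\label{e:lei}
\frac d{dt}\int\phi(v-c)^2+\int\phi v_{xx}^2\\
\le C\int_{\operatorname{supp}\phi}\bigl(|v-c|^2+|v-c|^3+v_x^2+|v_x|^3+\kappa^2\bigr).
\end{multline}
On a bounded cylinder, the $L^\infty L^2\cap L^2H^2$ norm of $v-c$ controls $v-c$ and $v_x$ in $L^{10/3}$.

Let $e(t)$ be the supremum, over unit intervals, of $\sup_{t'\le t}\int v^2+\int_0^t\!\int v_{xx}^2$. Taking $c=0$ and interpolating the term $v_x^2$, we get
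$$e(t)\le C\varepsilon_0^2+C\int_0^te+Ce(t)^{3/2},\qquad t\le8^4.$$
By continuity $e(8^4)\le C\varepsilon_0^2$, and \eqref{e:ap1} follows by interpolation.

\emph{Step 2: smallness at all scales.} Extend $v$ and $z$ by zero to $t<0$. The equation then holds away from the supports of the seeds at time $0$. Fix a point $(x,t)$ with $\varrho\ge4$ and $t\le8^4$. For $r\le1$ let
$$Q_r=(x-r,x+r)\times(t-r^4,t],\qquad y(r)=r^{-2/3}\|v_x\|_{L^3(Q_r)}+\kappa r.$$
By Step 1, $y(1)\le C\varepsilon_0$. We claim that, if $y(r)\le1$ and $\theta\le\frac12$,
\begin{equation}\label{e:decay}
y(\theta r)\le C\theta y(r)+C_\theta y(r)^{7/6}.
\end{equation}

By scaling we may take $r=1$; write $y=y(1)$. By the equation, a smoothly weighted spatial mean of $v$ varies by at most $Cy$ in time. So $\|v-c\|_{L^3(Q_1)}\le Cy$ for some $c$, and \eqref{e:lei} gives $\|v_x\|_{L^{10/3}(Q_{1/2})}\le Cy$.

Split $v_x=w_1+w_2$, with $w_1=-\partial_x^3G*(\mathbf 1_{Q_1}F(h_x))$. Since $\partial_x^3G\in L^{6/5}_{loc}$, we have $\|w_1\|_{L^2(Q_1)}\le Cy^2$. The function $w_2$ solves the homogeneous linear equation in $Q_1$, so $|w_2|\le Cy$ on $Q_{1/2}$. Interpolation between $L^2$ and $L^{10/3}$ gives $\|w_1\|_{L^3(Q_{1/2})}\le Cy^{7/6}$. This proves \eqref{e:decay}, and by iteration $y(r)\le C\varepsilon_0$ for all $r\le1$.

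\emph{Step 3: a pointwise bound.} The same splitting, at scale $r$, now yields
$$|h_x(x,t)|\le C\varepsilon_0/r+Cr\sup_{Q_r}h_x^2.$$
Let $\delta=\min(1,\varrho-4)$, and let $X$ be the supremum of $\delta|h_x|$ over $\varrho\ge4$, $t\le8^4$. It is finite because $h_x$ is continuous. Taking $r=\theta\delta$, we find $X\le C\varepsilon_0/\theta+C\theta X^2$ for all $\theta\le\frac14$. The choice $\theta=\min(\frac14,\frac1{2CX})$ gives $X\le C\varepsilon_0$, if $\varepsilon_0$ is small. This proves \eqref{e:ap2} for $5\le\varrho\le6$.

\emph{Step 4: decay.} We may assume $\kappa>0$. Let $Y$ be the supremum of $|h_x|/(\kappa+\varepsilon_0\varrho^{-3})$ over $\varrho\ge5$ and $t\le T'$, where $T'\le T$. We have $|\partial_x^3G_t(x)|\le C(|x|+t^{1/4})^{-4}$, and the parabolic dimension is $5$. Hence, where $\varrho_j\ge6$, the convolution of $|\partial_x^3G|$ with $\mathbf 1_{\varrho_j\ge5}\varrho_j^{-6}$ is at most $C\varrho_j^{-4}$.

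At a point with $\varrho\ge6$, Duhamel's formula and \eqref{e:ap1} therefore give
$$|h_x|\le\kappa+C\varepsilon_0\sum_j\varrho_j^{-4}+CY^2\Bigl(\kappa^2T^{1/4}+\varepsilon_0^2\sum_j\varrho_j^{-4}\Bigr).$$
Since $\sum_j\varrho_j^{-4}\le C\varrho^{-3}$, we obtain $Y\le C+C\varepsilon_0Y^2$. At $T'=0$ we have $Y\le1$, and a continuity argument in $T'$ completes the proof.
\end{proof}

We fix $\varepsilon_0$ so small that the lemma holds and the constant $\frac12$ below is valid.

\begin{cor}\label{c:apriori}
Let $h(0)=g+m''$, where $m$ is a seed of size $\rho\le1$ and $\|g'\|_\infty\le\nu^{1/2}$. Let $8\le R_1\le R\le\min(\nu^{-1/10},\Lambda/2)$ and $t\le1$. Then, w.o.p.,
$$I(R)\le\tfrac12\rho^3+C\nu^{1/2},\qquad I(R)-I(R_1)\le\frac C{R_1},\qquad\int_0^t\!\!\int_{-R}^RF(h_x)\le Ct^{1/2}.$$
\end{cor}
\begin{proof}
By \eqref{e:noise}, the lemma applies w.o.p.\ with $T=R^4$ and $\kappa=C\nu^{1/2}$. Use \eqref{e:ap1} near the seed and integrate the square of \eqref{e:ap2} elsewhere, noting that $\kappa^2R^5\le C\nu^{1/2}$. For the first bound, rescale by $\rho$ beforehand.
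\end{proof}

\section{Two coupling lemmas}\label{s:tools}
Both proofs use a consequence of Girsanov's theorem and Pinsker's inequality. Adding to \eqref{e:trunc} an adapted force $f$, with $\|f\|_{L^2_{t,x}}\le\delta$ almost surely, changes the law of the solution by at most $\delta/\nu$ in total variation.

\begin{lemma}\label{l:lip}
Let $h_0,\tilde h_0\in C^1$ have slopes at most $K$, where $K\ge1$, and let $\tau\le cK^{-4}$. The laws of the corresponding solutions on $[\tau,\infty)$ are within
$$C\tau^{-1/2}\nu^{-1}\|h_0-\tilde h_0\|_2+O(\nu^\infty)$$
in total variation.
\end{lemma}
\begin{proof}
By the short time estimates we may replace $N$ by $\min(N,CK)$ on $[0,\tau]$, at a cost $O(\nu^\infty)$. Drive both solutions by the same noise, and add the force $f=-d/(\tau-t)$ to the equation for $\tilde h$, where $d=\tilde h-h$. Then
$$\frac d{dt}\|d\|_2^2\le\Bigl(CK^4-\frac2{\tau-t}\Bigr)\|d\|_2^2.$$
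So $\|d(t)\|_2\le C(1-t/\tau)\|d(0)\|_2$. The solutions meet at time $\tau$, and $\|f\|_{L^2_{t,x}}\le C\tau^{-1/2}\|d(0)\|_2$.
\end{proof}

The next lemma says that distant seeds evolve almost independently. We have no stability estimate near a seed that is uniform in $N$. We therefore use a force that screens each seed from the outside.

\begin{lemma}[Locality lemma]\label{l:local}
Fix $c>0$ and let $\nu^{-c}\le R\le\nu^{-1/10}$. Let $h$ start at \eqref{e:data}, where $\|g'\|_\infty\le R^{-2}$ and the windows $|x-x_j|<R^5$ are disjoint. For the points $x_j$ in one period, let $h^j$ be independent solutions on circles of lengths in $[2R^5,1/\nu]$, starting at $g_j+m_j''$. Assume that $\|g_j'\|_\infty\le R^{-2}$ and that $g_j=g(x_j+\cdot)$ on $(-R^5,R^5)$.

Then the joint laws of $(h(x_j+\cdot,\cdot))_j$ and of $(h^j)_j$, restricted to $B(R)$, are within $O(\nu^\infty)$ in total variation.
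\end{lemma}
\begin{proof}
Let the noise of $h^j$ agree with $\eta(x_j+\cdot,\cdot)$ on $|x|<R^5$, and be independent of everything else outside. For $0<\delta\le\min(1,N^{-2})$ put
$$k(x)=\bigl(\delta+(|x|-R)_+^2\bigr)^{-1/2},\qquad\Theta=C_2k^4\mathbf 1_{|x|\le R+1},$$
where $C_2$ is a large absolute constant. Let $\tilde h$ have the same initial condition and noise as $h$, and in each window the additional force $-\Theta d_j$, where $d_j=\tilde h(x_j+\cdot)-h^j$.

We switch the force off at a stopping time $T_*$. This is the first time at which, for some $j$, the slope of $\tilde h(x_j+\cdot)$ or of $h^j$ reaches $1$ in absolute value on $R\le|x|\le R^5$, or the time $R^4$ if that comes first. Before $T_*$, the function $d=d_j$ solves on $|x|<R^5$
$$d_t+d_{xxxx}+\beta d_{xx}+(bd_x)_{xx}=-\Theta d,\qquad d(0)=0,$$
with $|b|\le2N\le2k$ for $|x|\le R$, and $|b|\le2$ elsewhere.

Let $\zeta\in C_c^\infty(-R^5,R^5)$ be a cut-off at unit scale, equal to $1$ for $|x|\le R^5-1$. Where $\zeta>0$ set
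$$w=\zeta^4k^8e^{-\sqrt{1+x^2}},\qquad\varkappa=k+1/\zeta.$$
Then $|w'|\le Cw\varkappa$, $|w''|\le Cw\varkappa^2$, $|\varkappa'|\le C\varkappa^2$ and $|b|\le2\varkappa$. Integration by parts gives, for every $\epsilon>0$,
$$\int w\varkappa^2d_x^2\le\epsilon\int wd_{xx}^2+C_\epsilon\int w\varkappa^4d^2.$$
Testing the equation with $wd$, we therefore obtain for $y=\int wd^2$
$$\tfrac12y'+\int w\Theta d^2\le C\int w\varkappa^4d^2.$$

On $|x|\le R+1$ the part of the right-hand side that contains $k^4$ is absorbed by the left-hand side, if $C_2$ is large. What remains is at most
$$Cy+C\int_{R^5-1\le|x|\le R^5}e^{-|x|}d^2.$$
Since $|d_x|\le2$ for $|x|\ge R$, we have $d^2\le C(R^{10}+e^Ry)$ there. Thus $y'\le Cy+e^{-R^5/2}$, and $y\le e^{-R^5/3}$ up to time $T_*\le R^4$.

Now $\Theta^2\le Ce^Rw$, and there are at most $1/\nu$ windows. So the total force has $L^2_{t,x}$ norm $O(\nu^\infty)$, surely and uniformly in $\delta$. Hence the laws of $\tilde h$ and $h$ are within $O(\nu^\infty)$. By \eqref{e:noise} and Lemma \ref{l:apriori}, w.o.p.\ the slopes of $h(x_j+\cdot)$ and $h^j$ are $O(R^{-2})$ on $R\le|x|\le R^5$, $t\le R^4$. The same then holds for $\tilde h$, so $T_*=R^4$ w.o.p.

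On this event $\int_{-R}^Rd_j^2\le\delta^4$ for all $j$ and all $t\le R^4$. Take any Lipschitz function with values in $[0,1]$ on the product of the spaces $C([0,R^4];L^2(-R,R))$, and let $\delta\to0$. Its expectations under the two laws in the statement differ by $O(\nu^\infty)$, independently of its Lipschitz constant. The supremum over such functions is the total variation distance.
\end{proof}

\end{document}
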